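\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{problem}[thm]{Problem}
\theoremstyle{remark}
\newtheorem{conv}[thm]{Convention}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\LL}{\mathbb L}
\newcommand{\Ob}{\mathrm{Ob}}

\begin{document}

\title[Anti-self-dual Hermitian metrics]{Anti-self-dual Hermitian metrics on compact non-K\"ahler complex surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every Hopf surface and every Kato surface has a blow-up which carries an anti-self-dual Hermitian metric, and that Enoki surfaces carry such metrics without any blow-up. Together with the recently announced global spherical shell theorem, this completes the bimeromorphic classification of compact anti-self-dual Hermitian surfaces.
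\end{abstract}

\maketitle

\section{Introduction}

The problem of determining which compact complex surfaces $S=(M,J)$ admit an anti-self-dual Hermitian metric goes back to Boyer~\cite{Boyer}. When $b_1(M)$ is even, such a metric is conformal to a scalar-flat K\"ahler metric, so that $S$ is either ruled or Ricci-flat. Conversely, Kim, LeBrun and Pontecorvo~\cite{KLP} proved that every ruled surface has a blow-up with a scalar-flat K\"ahler metric. Together with Yau's theorem, this solves the problem up to bimeromorphic equivalence in the K\"ahler case. Here and below, a \emph{blow-up} is a finite, possibly empty, sequence of blow-ups of points.

\vspace{0.2cm}
When $b_1(M)$ is odd, Boyer showed that $S$ belongs to class VII, and that the metric is \emph{locally conformally K\"ahler} (lcK) with scalar-flat local K\"ahler metrics. The basic examples are the conformally flat Hopf surfaces~\cite{Pontecorvo}. LeBrun~\cite{L2} found examples on blow-ups of diagonal Hopf surfaces and on parabolic Inoue surfaces. Fujiki and Pontecorvo~\cite{FP} used twistor methods to obtain examples on all hyperbolic and half Inoue surfaces, and on small deformations of some of these surfaces. To our knowledge, the problem has remained open, even up to blow-up, for general non-diagonal Hopf surfaces, Enoki surfaces and intermediate Kato surfaces.

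\vspace{0.2cm}
Our main result is the non-K\"ahler counterpart of the Kim--LeBrun--Pontecorvo theorem.

\begin{thm}\label{thm:main}
Let $S$ be a Hopf surface, primary or secondary, or a Kato surface. Then some blow-up of $S$ admits an anti-self-dual Hermitian metric.
\end{thm}

A class VII surface with $b_2=0$ is a Hopf or an Inoue--Bombieri surface, see \cite{Teleman}. The global spherical shell theorem, announced in \cite{GSS}, states that a minimal class VII surface with $b_2>0$ is a Kato surface. We use it only in the following consequence of Theorem~\ref{thm:main}.

\begin{cor}\label{cor}
Granting the global spherical shell theorem, a compact complex surface with odd first Betti number is bimeromorphic to an anti-self-dual Hermitian surface if and only if it is of class {\rm VII} and its minimal model is not an Inoue--Bombieri surface.
\end{cor}

For Kato surfaces, Theorem~\ref{thm:main} is obtained from the next two results.

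\begin{thm}\label{thm:enoki}
Every sufficiently small deformation of a parabolic or hyperbolic Inoue surface admits an anti-self-dual Hermitian metric. In particular, every Enoki surface admits one.
\end{thm}

\begin{thm}\label{thm:degeneration}
Let $S$ be a Kato surface with $b_2(S)\ge 2$ which is not an Enoki surface. Then there is a hyperbolic Inoue surface having arbitrarily small deformations which are blow-ups of $S$.
\end{thm}

The hyperbolic case of Theorem~\ref{thm:enoki} overlaps with the deformation results of \cite{FP}; we give an independent proof.

\vspace{0.2cm}
Our starting point is the method by which Apostolov and Dloussky~\cite{AD} produce locally conformally symplectic forms taming $J$. They regard the Lee class as an unknown, and study the analytic family of elliptic operators obtained by twisting with it. The positivity of a principal eigenfunction shows that the obstruction to their equation moves with the Lee class, and the vanishing of $H^2(S,\mathcal L)$ for flat line bundles $\mathcal L$ relates $(1,1)$-forms to taming forms. We apply this scheme to the scalar curvature equation. Its linearization has order four, but on LeBrun's surfaces it factors into two operators of order two. Its cokernel then contains a non-negative function, and this obstruction is removed by moving the Lee class (Proposition~\ref{p:circle}). Analyticity in the twist disposes of the non-invariant obstructions on Inoue surfaces (Lemma~\ref{l:modes}).

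The deformation theory is set up in Section~\ref{s:deformations} and applied in Sections~\ref{s:circle} and~\ref{s:toric}. Theorems~\ref{thm:degeneration} and~\ref{thm:main} are proved in Section~\ref{s:surfaces}. The strategy of degenerating blow-ups of a given surface to a model is borrowed from \cite{KLP}. Appendix~\ref{a:gluing} contains a gluing theorem, needed only for non-diagonal Hopf surfaces.

We do not determine which blow-ups are necessary. In particular, we leave open

\begin{problem}
Which intermediate Kato surfaces themselves admit an anti-self-dual Hermitian metric?
\end{problem}

\section{Deformations of scalar-flat locally conformally K\"ahler metrics}\label{s:deformations}

\begin{conv}
We put $d^c=i(\bar\partial-\partial)$. On a K\"ahler surface, $\Lambda$ is the trace, with $\Lambda\omega=2$, and $\Delta=\Lambda dd^c$. The Ricci form is $\rho$ and the scalar curvature is $s=2\Lambda\rho$.

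Let $F$ be an lcK form on $S=(M,J)$, so that $dF=\theta\wedge F$ with $\theta$ closed. On the universal cover $\tilde S$ choose $h>0$ with $dh=-h\theta$. Then $\omega=hF$ is K\"ahler, and $\gamma^*h=\chi(\gamma)h$ for a character $\chi:\pi_1(M)\to\R_{>0}$. A function or form $\phi$ on $\tilde S$ has \emph{weight} $z\in\C$ if $\gamma^*\phi=\chi(\gamma)^z\phi$ for all $\gamma$. Multiplication by $h$ identifies forms on $M$ with forms of weight $1$, and turns $d_\theta=d-\theta\wedge$, $d^c_\theta$, $\bar\partial_\theta$ into $d$, $d^c$, $\bar\partial$.

The function $\sigma(F)=h\,s(\omega)$ descends to $M$. We call $F$ \emph{scalar-flat} if $\sigma(F)=0$. By \cite{Boyer}, a Hermitian metric on a compact surface is anti-self-dual if and only if it is a scalar-flat lcK metric.
\end{conv}

The next lemma contains the known necessary condition in Corollary~\ref{cor}. It also gives the vanishing we need, by the degree argument of \cite{AD}.

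\begin{lem}\label{l:degree}
Let $F$ be a scalar-flat lcK form on a compact surface $S$ with odd first Betti number. Then $H^{0,2}_{\bar\partial_\theta}(S)=0$. Moreover, $S$ is of class {\rm VII} and is not a blow-up of an Inoue--Bombieri surface.
\end{lem}

\begin{proof}
After a conformal change, $F$ is Gauduchon. As $\theta\neq0$, Stokes' theorem gives
$$I:=\int_M dd^c\log h\wedge F=\int_M\theta\wedge J\theta\wedge F>0.$$
The Chern--Ricci form of $F$ is $\rho+dd^c\log h$, and $\rho\wedge F=0$. Hence $2\pi\deg\mathcal K_S=-I$. Let $\mathcal L$ be the flat line bundle whose sections are the functions of weight $-1$. Its metric $h^2|\cdot|^2$ has curvature $-dd^c\log h$, so $2\pi\deg\mathcal L=-I$. Thus $H^0(S,\mathcal K_S\otimes\mathcal L)=0$, and this space is Serre dual to $H^{0,2}_{\bar\partial_\theta}(S)$.

Since $\deg\mathcal K_S<0$, all plurigenera vanish. The canonical bundle of an Inoue--Bombieri surface has a metric of semi-positive curvature, so the canonical bundle of any of its blow-ups has non-negative degree.
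\end{proof}

For the rest of this section, $F$ is a scalar-flat lcK form and $\pi_1(M)$ contains $\Z$ as a subgroup of finite index.

\begin{defn}
A \emph{variation} is a closed real $(1,1)$-form $\dot\omega$ on $\tilde S$ such that, for some $c\in\R$,
\begin{equation}\label{variation}
\gamma^*\dot\omega=\chi(\gamma)\big(\dot\omega+c\log\chi(\gamma)\,\omega\big),\qquad\gamma\in\pi_1(M).
\end{equation}
The corresponding derivative $\dot s=-\Delta\Lambda\dot\omega-2\langle\rho,\dot\omega\rangle$ of the scalar curvature has weight $-1$. The \emph{obstruction space} $\Ob(F)$ consists of the smooth real functions $v$ of weight $-1$ such that $\int_Mv\,\dot s\,\omega^2=0$ for all variations.
\end{defn}

The constant $c$ is the speed of the Lee class. Indeed, $\dot\omega$ is a variation exactly when $\dot F=h^{-1}(\dot\omega-c\log h\,\omega)$ is a real $(1,1)$-form on $M$ with $d_\theta\dot F=c\,\theta\wedge F$.

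For $\dot\omega=dd^c\phi$ we write $\dot s=\LL\phi$. As $s=0$, the elliptic operator $\LL$ is a negative multiple of $\mathcal D^*\mathcal D$, where $\mathcal D\phi=\bar\partial\nabla^{1,0}\phi$, see \cite{LS}. It lowers the weight by $2$. Taking $\phi$ of weight $1$, we see that every $v\in\Ob(F)$ satisfies $\LL v=0$.

The following is a version of Goto's stability theorem~\cite{Goto}.

\begin{lem}\label{l:family}
There is a variation with $c=1$. Moreover, let $\dot\omega_1,\dots,\dot\omega_l$ be variations, with constants $c_i$. For complex structures $J'$ close to $J$ and small $\epsilon\in\R^l$, there are lcK forms $F_{J',\epsilon}$ on $(M,J')$ with Lee form $\theta_\epsilon=(1+\sum c_i\epsilon_i)\theta$ such that
$$F_{J,\epsilon}=F+\sum\epsilon_i\dot F_i+O(|\epsilon|^2).$$
They are smooth in $\epsilon$ and, with all their derivatives, continuous in $J'$.
\end{lem}

\begin{proof}
The character $\chi$ is non-trivial on a subgroup $\Z$ of finite index, so $H^1_{-\theta}(M)=0$. By duality, $H^3_\theta(M)=0$. Hence $\theta\wedge F=d_\theta\Omega$ for a real $2$-form $\Omega$. By Lemma~\ref{l:degree}, $\Omega^{0,2}=\bar\partial_\theta\beta$. Then $\dot F=\Omega-d_\theta(\beta+\bar\beta)$ defines a variation with $c=1$.

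By the same vanishing results, the $d_{\theta_\epsilon}$-Laplacian on $3$-forms and the $\bar\partial_{\theta_\epsilon}$-Laplacian on $(0,2)$-forms are invertible for $(J',\epsilon)$ near $(J,0)$. Let $G$ and $G'$ be their inverses. The form $\Omega'_\epsilon=F+\sum\epsilon_i\dot F_i$ satisfies $d_{\theta_\epsilon}\Omega'_\epsilon=O(|\epsilon|^2)$, so
$$\Omega_\epsilon=\Omega'_\epsilon-d_{\theta_\epsilon}^*G\,d_{\theta_\epsilon}\Omega'_\epsilon$$
is a locally conformally symplectic form taming $J'$. Put $\beta=\bar\partial_{\theta_\epsilon}^*G'\Omega_\epsilon^{0,2}$, with types taken for $J'$. Then $F_{J',\epsilon}=\Omega_\epsilon-d_{\theta_\epsilon}(\beta+\bar\beta)$ has the required properties.
\end{proof}

\begin{prop}\label{p:deform}
Let $J'$ be a complex structure on $M$ sufficiently close to $J$ in the $\mathcal C^\infty$ topology.
\begin{enumerate}
\item[\rm(i)] If $\Ob(F)=0$, then $(M,J')$ admits a scalar-flat lcK metric.
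\item[\rm(ii)] If $\Ob(F)$ contains no non-zero function $v\ge0$, then a blow-up of $(M,J')$ admits a scalar-flat lcK metric.
\end{enumerate}
\end{prop}

\begin{proof}
(i) On functions of weight $1$, the operator $\LL$ has finite-dimensional cokernel. By hypothesis, this cokernel is spanned by the $\dot s$ of finitely many variations. For the corresponding family of Lemma~\ref{l:family}, consider the map
$$\R^l\times\mathcal C^{4,\alpha}(M)\ni(\epsilon,\phi)\longmapsto\sigma\big(F_{J',\epsilon}+d_{\theta_\epsilon}d^c_{\theta_\epsilon}\phi\big)\in\mathcal C^{0,\alpha}(M).$$
For $J'=J$ it vanishes at the origin and has surjective derivative there. The implicit function theorem gives a zero for $J'$ near $J$. The resulting metric is smooth by elliptic regularity, see \cite{LS}.

(ii) Some variation has $\dot s>0$ everywhere. Otherwise the Hahn--Banach theorem would give a non-zero positive measure annihilating all $h\dot s$. By ellipticity of $\LL$ it would be smooth, and would define a non-negative element of $\Ob(F)$.

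For this variation, $\sigma(F_{J,\epsilon})/\epsilon\to h\dot s>0$ as $\epsilon\to0$. If $J_n\to J$ and $\delta_n\downarrow0$ slowly enough, then also $\sigma(F_{J_n,\delta_n})/\delta_n\to h\dot s$. The claim follows from Theorem~\ref{A:1}.
\end{proof}

We shall repeatedly use the following consequence of the expansion in spherical harmonics, where $R$ is the distance to the origin.
\begin{equation}\label{liouville}
\text{A harmonic function on $\R^d\setminus\{0\}$ bounded by $CR^a$ is homogeneous of degree $a$.}
\end{equation}
Such a function vanishes if $a\notin\Z$. It is a multiple of $R^{2-d}$ if $a=2-d$.

\section{Surfaces with a circle action}\label{s:circle}

We recall LeBrun's construction \cite{L1,L2}. Consider a K\"ahler surface with an isometric circle action, a moment map $\mu$, and an invariant holomorphic coordinate $\zeta=x+iy$. Where the action is free, the metric and its scalar curvature are
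\begin{equation}\label{toda}
g=We^u|d\zeta|^2+Wd\mu^2+W^{-1}\eta^2,\qquad s=-\frac{u_{xx}+u_{yy}+(e^u)_{\mu\mu}}{We^u},
\end{equation}
with $\eta$ a connection form. The function $e^u$ is the ratio of $\omega^2$ to a volume form which depends only on $J$, $\zeta$ and the action.

Let $\Gamma\subset\C^*$ be a discrete cocompact subgroup. It acts on the hyperbolic space $\{(\zeta,q):q>0\}$ by $\gamma(\zeta,q)=(\gamma\zeta,|\gamma|q)$. Let $P$ be either
\begin{enumerate}
\item[(a)] one $\Gamma$-orbit lying off the axis $\zeta=0$, or
\item[(b)] a union of $k\ge1$ orbits on the axis, where $\Gamma=\langle t\rangle$ and $0<|t|<1$.
\end{enumerate}
Put $G_p=\frac12(\coth\mathrm{dist}(\cdot,p)-1)$ and $V=1+\sum_{p\in P}G_p$. The series converges geometrically, and $V=1$ on $\{q=0,\ \zeta\ne0\}$. With
$$\mu=q^2/2,\qquad e^u=2\mu,\qquad We^u=V,$$
the metric \eqref{toda} extends to a smooth scalar-flat K\"ahler metric on a surface $\tilde S$ with orbit space $\{q\ge0\}\setminus\{0\}$. The fixed set consists of the curve $E=\{\mu=0\}\cong\C^*$ and of isolated points over $P$. Each $\gamma\in\Gamma$ lifts to a holomorphic homothety with $\chi(\gamma)=|\gamma|^2$, uniquely up to the circle action. We call the quotient of $\tilde S$ by a free lift of $\Gamma$ a \emph{LeBrun surface}.

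\begin{lem}[cf.~\cite{L2}]\label{l:lebrun}
Every parabolic Inoue surface is a LeBrun surface. So is a one-point blow-up of any Hopf surface whose group consists of diagonal matrices and contains a contraction ${\rm diag}(\alpha,\beta)$ with $|\alpha|<|\beta|$.
\end{lem}

\begin{proof}
In case (b), the axis gives an infinite chain of $(-2)$-curves. The quotient is the parabolic Inoue surface with $b_2=k$ and multiplier $t$, and both parameters are arbitrary.

In case (a), put $f_p=-\int_q^\infty G_p\,dq/q$. Then $f_p(0,0)=\log\kappa$, where
$$\kappa=|\zeta_p|\,(|\zeta_p|^2+q_p^2)^{-1/2}.$$
There is a holomorphic function $w$ on $\tilde S$, rotated by the circle, with
$$\log|w|=\log q+\sum_{q_p\le1}f_p+\sum_{q_p>1}(f_p-\log\kappa).$$
The map $(w,\zeta)$ presents $\tilde S$ as the blow-up of $\C^2\setminus\{0\}$ at the points $(0,\zeta_p)$. Let $e$ be the order of the torsion subgroup of $\Gamma$, and let $\beta$, with $|\beta|<1$, generate $\Gamma$ modulo torsion. The formula shows that the lifts of torsion elements preserve $|w|$, while those of $\beta$ multiply it by $|\beta|\kappa^e$.

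The group of the given Hopf surface acts freely on the $\zeta$-axis, so we may take it as $\Gamma$. As $\kappa\in(0,1)$ is arbitrary, we can match the moduli of its multipliers on $w$. The arguments are adjusted by the circle action.
\end{proof}

\begin{prop}\label{p:circle}
On a LeBrun surface, $\Ob(F)$ contains no non-zero circle-invariant function. In particular, it contains no non-zero function $v\ge0$.
\end{prop}

\begin{proof}
The second assertion follows from the first by averaging. Put $R^2=|\zeta|^2+q^2$, a smooth positive function of weight $1$, and
$$\mathcal Av=v_{xx}+v_{yy}+2\mu v_{\mu\mu},\qquad\mathcal A^*f=f_{xx}+f_{yy}+(2\mu f)_{\mu\mu}.$$
Then $\mathcal A^*=\partial_x^2+\partial_y^2+\partial_q^2+\frac3q\partial_q$ is the Laplacian of $\R^6=\R^2\times\R^4$, with $q$ the radius in $\R^4$. Also $\mathcal A(\mu f)=\mu\mathcal A^*f$.

Smooth invariant functions on $\tilde S$ are smooth in $(\zeta,\mu)$ away from $P$, and Lipschitz near $P$. For such functions $v$ and $f$, of weights $-1$ and $0$, integration by parts over a fundamental domain therefore gives
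\begin{equation}\label{green}
\int(v\mathcal A^*f-f\mathcal Av)\,dx\,dy\,d\mu=-2\int_{E/\Gamma}vf\,dx\,dy.
\end{equation}

\vspace{0.2cm}
\noindent{\bf Step 1.} We factor the linearized equation. Let $\dot\omega$ be an invariant closed real $(1,1)$-form, and let $\dot\mu$ be the variation of the moment map, normalized to vanish on $E$. The variation of $u$ at a given point of $\tilde S$ is $\Lambda\dot\omega$. At given $(\zeta,\mu)$ it is thus
$$f=\Lambda\dot\omega-\dot\mu/\mu,$$
which is a smooth function on $\tilde S$. By \eqref{toda},
\begin{equation}\label{factor}
\dot s=-V^{-1}\mathcal A^*f.
\end{equation}
For $\dot\omega=\omega$ we get $f=1$. For $\dot\omega=dd^c\phi$ we have $V\Delta\phi=\mathcal A\phi+2\phi_\mu$ and $\dot\mu=\phi_\mu/W$, so that $f=V^{-1}\mathcal A\phi$.

The volume form is $V\,dx\,dy\,d\mu\,\eta$. Hence an invariant $v\in\Ob(F)$ satisfies
\begin{equation}\label{orth}
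\int v\,\mathcal A^*f\,dx\,dy\,d\mu=0
\end{equation}
for the function $f$ of every invariant variation. Fix such a $v$.

\vspace{0.2cm}
\noindent{\bf Step 2.} We show that $\mathcal Av=0$. As $\LL v=0$, the smooth function $V^{-1}\mathcal Av$, which has weight $-2$, is harmonic on $\R^6\setminus\{0\}$ away from $P$. The set over $P$ has codimension three, so it is removable. By \eqref{liouville}, $\mathcal Av=aVR^{-4}$ for a constant $a$.

On $E$ this reads $v_{xx}+v_{yy}=a|\zeta|^{-4}$. Using \eqref{liouville} again,
$$v|_E=\tfrac a4|\zeta|^{-2}+{\rm Re}(b\zeta^{-2}),\qquad b\in\C.$$
Now \eqref{green} with $f=1$ gives
$$a\int VR^{-4}\,dx\,dy\,d\mu=\frac a2\int_{E/\Gamma}|\zeta|^{-2}\,dx\,dy=a\int R^{-4}\,dx\,dy\,d\mu.$$
For the last equality, note that over a shell $e^{-\ell}\le R\le1$ both sides equal $a\pi\ell$. Since $V>1$ for $q>0$, we get $a=0$.

\vspace{0.2cm}
\noindent{\bf Step 3.} We show that $b=0$. Otherwise $\zeta^2$ has weight $1$. Then $dd^c\phi$, with $\phi={\rm Re}(\bar b\zeta^2)\log R$, is a variation with $c=0$. On $E$ its function $f$ equals $4|\zeta|^{-2}{\rm Re}(\bar b\zeta^2)=4|\zeta|^2v$. By \eqref{green}, \eqref{orth} and Step~2, $\int_{E/\Gamma}|\zeta|^2v^2=0$, a contradiction.

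So $v=\mu v_1$ with $v_1$ smooth of weight $-2$ and $\mathcal A^*v_1=0$. By \eqref{liouville}, $v=a'\mu R^{-4}$ for a constant $a'$. In particular, $v$ does not change sign.

\vspace{0.2cm}
\noindent{\bf Step 4.} We now move the Lee class. By Lemma~\ref{l:family} and averaging, there is an invariant variation with $c=1$. By \eqref{variation}, its function is $f=\log R^2+f_0$ with $f_0$ of weight $0$. As $\mathcal Av=0$ and $v|_E=0$, \eqref{green} shows that $f_0$ does not contribute to \eqref{orth}. Since $\mathcal A^*\log R^2=8R^{-2}$, we obtain
$$8a'\int\mu R^{-6}\,dx\,dy\,d\mu=0.$$
Hence $v=0$.
\end{proof}

\section{Parabolic and hyperbolic Inoue surfaces}\label{s:toric}

Let $S$ be a parabolic or hyperbolic Inoue surface. We use the toric description of $S$, see \cite{Oda,Dl2}. The universal cover $\tilde S$ is an open subset of a smooth toric surface of infinite type, and is invariant under the compact torus $T$. The generator $\gamma$ of $\pi_1(S)=\Z$ is a monomial map with matrix $A\in{\rm SL}(2,\Z)$. The compact toric curves of $\tilde S$ have negative self-intersection; we denote their primitive rays by $\nu$.

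In the parabolic case $\gamma(w,\zeta)=(\zeta^kw,t\zeta)$, and the rays $\nu$ are $(j,1)$, $j\in\Z$. We let $T_0\subset T$ be the circle rotating $w$. This is the circle of Section~\ref{s:circle}. LeBrun's metric is $T$-invariant, because $P$ lies on the axis.

In the hyperbolic case $\gamma(z)=z^A$, where $A$ has eigenvalues $\alpha>1>\alpha^{-1}>0$. In an eigenbasis of $A$, the rays $\nu$ form two infinite chains, which subdivide the quadrants $\{\nu_1>0,\ \pm\nu_2>0\}$. Put $\xi=(\log|z_1|,\log|z_2|)$. Then $\tilde S$ is the union of the toric curves and of the region where the first component of $\xi$ in the eigenbasis is negative. We let $T_0=T$.

In both cases, a character $m$ of $T$ which is non-trivial on $T_0$ has an infinite orbit under $\gamma$, and $\langle m,\nu\rangle<0$ for some ray $\nu$.

The next proof uses analytic continuation in the twist, as in \cite{AD} and in Taubes' analysis on periodic ends~\cite{Taubes}.

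\begin{lem}\label{l:modes}
Let $F$ be a scalar-flat lcK form on $S$ such that $\omega$ is $T$-invariant. Then every solution of $\LL\phi=0$, of any weight $z\in\C$, is $T_0$-invariant.
\end{lem}

\begin{proof}
Let $N_z$ be the space of complex solutions of weight $z$ whose $T_0$-average vanishes. We must show that $N_z=0$. Any $\phi\in N_z$ has a Fourier expansion $\sum\phi_m$ on $\tilde S$, over the characters $m$ which are non-trivial on $T_0$, and $\LL\phi_m=0$ for each $m$.

First let $z=0$. We can integrate $\bar\phi\,\LL\phi\,\omega^2$ by parts on $M$, which gives $\mathcal D\phi=0$. So $\nabla^{1,0}\phi_m$ is a holomorphic vector field. Choose a compact toric curve with $\langle m,\nu\rangle<0$. A holomorphic function near this curve which transforms by $m$ must vanish. The field $\nabla^{1,0}\phi_m$ is tangent to the compact curves, as they are negative. Near our curve it is therefore a combination of the generators of $T^\C$, with holomorphic coefficients transforming by $m$. Hence it vanishes. Then $\phi_m$ is holomorphic, and vanishes for the same reason. Thus $N_0=0$.

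After a conformal change of $F$, we may assume that $h$ is $T$-invariant. The operators $h^{2-z}\LL h^z$ then form a holomorphic Fredholm family on the functions on $M$ with zero $T_0$-average. As $N_0=0$, the set $Z=\{z:N_z\neq0\}$ is discrete.

On the other hand, $\gamma^*$ permutes our characters freely. So there are integers $j(m)$ with $j(\gamma^*m)=j(m)+1$. For $\phi\in N_z$ and $\vartheta\in\R$, the series $\phi'=\sum e^{-i\vartheta j(m)}\phi_m$ converges in $L^2_{\rm loc}$ to a solution of $\LL\phi'=0$. It satisfies $\gamma^*\phi'=e^{i\vartheta}\chi(\gamma)^z\phi'$, and it is non-zero if $\phi$ is. Hence $Z+i\R=Z$, and $Z$ is empty.
\end{proof}

For hyperbolic Inoue surfaces we use Joyce's construction~\cite{Joyce}, in the K\"ahler form developed in \cite{CS,Do,AS}. We give the details, since the formulas are needed to compute $\Ob(F)$.

A $T$-invariant K\"ahler form has, on the open orbit, a convex potential $K(\xi)$ and moment map $x=\nabla K$. Let $*$ be the Hodge operator of the metric ${\rm Hess}\,K$ on the $\xi$-plane, and put $r=(\det{\rm Hess}\,K)^{1/2}$. Then, in any basis of determinant one,
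\begin{equation}\label{joyce}
dx_1=-r*d\xi_2,\qquad dx_2=r*d\xi_1.
\end{equation}
The Ricci form is $-dd^c\log r$. Thus $s=0$ if and only if
\begin{equation}\label{varpi}
\varpi:=-*dr=\frac{\partial\log r}{\partial\xi_2}\,dx_1-\frac{\partial\log r}{\partial\xi_1}\,dx_2
\end{equation}
is closed. In that case $\varpi=dy$, and $y+ir$ is a conformal coordinate. By \eqref{joyce}, the $\xi_i$ are then harmonic functions on $\R^3$, with $(y,r)$ as cylindrical coordinates. Conversely, two such harmonic functions with $\det(\xi_y,\xi_r)>0$ define a scalar-flat toric K\"ahler metric through \eqref{joyce}.

\begin{prop}\label{p:hyperbolic}
Every hyperbolic Inoue surface has a scalar-flat lcK form $F$ with $\Ob(F)=0$.
\end{prop}

\begin{proof}
{\bf Step 1.} We construct the metric. Fix $0<\beta<1$ and put $\kappa=\alpha^{-1/\beta}$. Let $\nu(a)$ be a step function on $\R\setminus\{0\}$ which runs through all the rays in order of increasing slope $\nu_2/\nu_1$, and satisfies $\nu(\kappa a)=A\nu(a)$. In the eigenbasis, $\nu_1=O(|a|^{-\beta})$ and $\nu_2=O(|a|^\beta)$. With $R_a=((y-a)^2+r^2)^{1/2}$, the integrals
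$$\xi_1=-\frac12\int_\R\frac{\nu_1(a)}{R_a}\,da,\qquad\xi_2=-\frac12\int_\R\nu_2(a)\Big(\frac1{R_a}-\frac1{|a|}\Big)da$$
therefore converge. They are harmonic for $r>0$, with $\xi_1<0$ and $\xi(\kappa y,\kappa r)=A\xi(y,r)$. Moreover,
\begin{equation}\label{jacobian}
r\det(\xi_y,\xi_r)=\frac{r^2}8\iint\frac{(a'-a)\det(\nu(a),\nu(a'))}{R_a^3R_{a'}^3}\,da\,da'>0.
\end{equation}

Near an open interval of the axis on which $\nu$ is constant, $\xi-\nu\log r$ is a smooth function of $(y,r^2)$. There \eqref{jacobian} has a positive limit as $r\to0$, since $r^2R_a^{-3}da\to2\delta_y$. So $(y,r^2)$ are smooth coordinates on the orbit space along the corresponding curve.

Near a jump point $a$, use the two adjacent rays as a basis. The toric coordinates then satisfy $|z_1|^2=e^{b_1}Y_+$ and $|z_2|^2=e^{b_2}Y_-$. Here $Y_\pm=R_a\pm(y-a)$, and the $b_i$ are smooth functions of $y-a=\frac12(Y_+-Y_-)$ and $r^2=Y_+Y_-$. So $Y_\pm$ are smooth coordinates on the orbit space at the fixed point.

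Thus $\xi$ induces an equivariant local diffeomorphism from $\{r\ge0\}\setminus\{0\}$ to $\tilde S/T$. Modulo $\Z$, both are compact annuli and the map is bijective on the boundary. It is therefore a diffeomorphism.

By \eqref{joyce}, $x$ is smooth in the above coordinates, and $\langle x,\nu\rangle$ is constant on the curve with ray $\nu$. Hence $\omega=\sum dx_i\wedge d\arg z_i$ extends smoothly to $\tilde S$. It is non-degenerate, because $r^2/|z_1z_2|^2$ is positive in each toric chart. Finally $\gamma^*\omega=\kappa\omega$, so we obtain a scalar-flat lcK form $F$ on $S$.

\vspace{0.2cm}
\noindent{\bf Step 2.} Let $v\in\Ob(F)$. By Lemma~\ref{l:modes}, $v$ is $T$-invariant. Let a dot denote the derivative at $\epsilon=0$ along the potentials $K+\epsilon v$, at fixed $\xi$. Then $\dot x=\nabla_\xi v$ and $\dot r=\frac r2\Delta v$.

By \eqref{varpi}, $\dot\varpi$ is a smooth form on $\tilde S$, of weight $-1$. It is closed because $\LL v=0$. Hence $\dot\varpi=d\dot y$ for a unique smooth invariant function $\dot y$ of weight $-1$.

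Along a toric curve, in a basis where its ray is $(1,0)$, we have $\partial\log r/\partial\xi_1=1$ and $dx_1=0$ for every $\epsilon$. So $d\dot y=-d\dot x_2$ there. As $\dot x$ vanishes at the fixed points, $\dot y$ takes the same value at all the fixed points of a chain. Having weight $-1$, it vanishes at all of them. Thus $\dot y=O(R_a)$ near each jump point $a$.

Put $X=\dot y\,\partial_y+\dot r\,\partial_r$. To first order in $\epsilon$, the function $y+ir+\epsilon(\dot y+i\dot r)$ is a conformal coordinate for the deformed metric. Expressed in this coordinate, $\xi$ remains harmonic to first order, and its variation is $-X\xi$. So $X\xi$ is harmonic off the axis of $\R^3$.

Now $r\xi_r$ is locally bounded away from the origin, and $\xi_y=O(1/R_a)$ near a jump point. Hence $X\xi$ is locally bounded, and extends harmonically to $\R^3\setminus\{0\}$. It satisfies $(X\xi)(\kappa y,\kappa r)=\kappa^{-2}A(X\xi)(y,r)$. Its components in the eigenbasis are thus bounded by $CR^{-2\mp\beta}$, and vanish by \eqref{liouville}. By \eqref{jacobian}, $X=0$.

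It follows that $r$ and $*$ do not vary to first order, so $d\dot x=0$ by \eqref{joyce}. Since $\dot x$ vanishes at the fixed points, $v$ is constant. As it has weight $-1$, it is zero.
\end{proof}

\vspace{0.2cm}
\noindent{\bf Proof of Theorem~\ref{thm:enoki}.}
For LeBrun's metric on a parabolic Inoue surface, $\Ob(F)=0$ by Lemma~\ref{l:modes} and Proposition~\ref{p:circle}. In the hyperbolic case we use Proposition~\ref{p:hyperbolic}. The first assertion then follows from Proposition~\ref{p:deform}(i).

An Enoki surface is defined by a contracting germ
$$(w,\zeta)\longmapsto\Big(\zeta^kw+\sum_{i=1}^ka_i\zeta^i,\ t\zeta\Big),$$
see \cite{Favre} and Section~\ref{s:kato} below. For fixed $k$ and $t$, these surfaces form a holomorphic family over $a\in\C^k$, whose fibre at $0$ is a parabolic Inoue surface. Rescaling $w$ identifies the fibres at $a$ and $\tau a$ for every $\tau\neq0$. So every Enoki surface is an arbitrarily small deformation of a parabolic Inoue surface. \hfill$\Box$

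\section{Hopf and Kato surfaces}\label{s:surfaces}

\subsection{Hopf surfaces}
By the classification of Kodaira and Kato~\cite{Kato}, the group of a Hopf surface is, in suitable coordinates, of one of the following kinds:
\begin{enumerate}
\item[(1)] a subgroup of $\R_{>0}\cdot{\rm U}(2)$;
\item[(2)] a group of diagonal matrices containing a contraction ${\rm diag}(\alpha,\beta)$ with $|\alpha|<|\beta|$;
\item[(3)] the group generated by a contraction $(z_1,z_2)\mapsto(\beta^mz_1+\lambda z_2^m,\beta z_2)$, with $\lambda\neq0$, and a finite diagonal group commuting with it.
\end{enumerate}

\begin{prop}\label{p:hopf}
Every Hopf surface has a blow-up with a scalar-flat lcK metric.
\end{prop}

\begin{proof}
In case (1) we take the flat metric on $\C^2\setminus\{0\}$. Case (2) is Lemma~\ref{l:lebrun}. In case (3), the surfaces $S_\lambda$ with $\lambda\neq0$ are all isomorphic, and they converge to a diagonal Hopf surface $S_0$ as $\lambda\to0$.

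If $m\ge2$, a one-point blow-up of $S_0$ is a LeBrun surface. It is a limit of one-point blow-ups of $S_\lambda$, so Propositions~\ref{p:circle} and~\ref{p:deform}(ii) apply.

If $m=1$, then $S_0$ is of kind (1). The flat metric $\frac14dd^c|z|^2$ has the variation $\frac14dd^c(|z|^2\log|z|^2)$, with $c=1$ and $\dot s=-8|z|^{-2}$. As $\dot s$ has a sign, Proposition~\ref{p:deform}(ii) applies again.
\end{proof}

\subsection{Kato surfaces}\label{s:kato}
We recall some facts from \cite{Dl1}. A \emph{datum} consists of a ball $B\subset\C^2$ centred at $0$, a blow-up $\pi:\hat B\to B$, and a holomorphic embedding $\iota$ of a neighbourhood of $\bar B$ into $\hat B$. Gluing the two ends of $\hat B\setminus\iota(B)$ by $\iota\circ\pi$ gives a compact surface $S(\pi,\iota)$. We put $\Phi=\pi\circ\iota$.

Kato surfaces with $b_2=k$ arise when $\pi$ blows up points $p_0=0,p_1,\dots,p_{k-1}$, and each of $p_1,\dots,p_{k-1}$, $p_k:=\iota(0)$ lies on the exceptional curve of its predecessor. The surface depends only on the conjugacy class of the germ $\Phi$. It is unchanged if the $k$ factors of $\Phi$, with $\iota$ absorbed in the last one, are permuted cyclically. It is an Enoki surface, the parabolic Inoue case included, if and only if ${\rm tr}\,D\Phi(0)\ne0$. The germ $z\mapsto z^A$, where $A\in{\rm SL}(2,\Z)$ has positive entries, defines a hyperbolic Inoue surface~\cite{Dl2}.

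We write
$$\mathsf a(u,v)=(uv,v),\qquad\mathsf b(u,v)=(u,uv)$$
for the two charts of a blow-up. The next two lemmas are of a standard kind, compare \cite{Dl1,Favre}.

\begin{lem}\label{l:model}
Let $(\pi,\iota)$ be any datum with $\Phi(0)=0$ and $D\Phi(0)=0$. If the germ of $\Phi$ at $0$ defines a Kato surface $S$, then $S(\pi,\iota)$ is a blow-up of $S$.
\end{lem}

\begin{proof}
Write $\pi=\pi'\circ\pi''$, where $\pi'$ blows up the successive images of $\iota(0)$ and $\pi''$ is an isomorphism near $\iota(0)$. Over a small ball $B'$, the pair $(\pi',\pi''\circ\iota)$ is a datum for $S$.

Put $X_0=B$. Let $X_{j+1}\to X_j$ replace the last embedded copy of $B$ by $\hat B$, and let $o_j\in X_j$ be the centre of that copy. Then $\varprojlim X_j$, with the point $(o_j)$ removed, is a neighbourhood of one end of the cyclic cover of $S(\pi,\iota)$. On it, $\Phi$ induces the deck transformation. Define $Y_j$ in the same way for $S$, starting from $B'$.

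By induction, the part of $X_j$ over $B'$ is a blow-up of $Y_j$ which is an isomorphism over the marked point. In the limit we get an equivariant, generically injective holomorphic map between neighbourhoods of the two ends. It extends by equivariance, and descends to a holomorphic map $S(\pi,\iota)\to S$ of degree one.
\end{proof}

\begin{lem}\label{l:determinacy}
Let $\Phi$ be the germ of a Kato surface with $b_2=k$, and suppose that $D\Phi(0)=0$. If $\psi(z)=z+O(|z|^l)$ with $l>2k$, then $\Phi\circ\psi$ is conjugate to $\Phi$.
\end{lem}

\begin{proof}
Let $(u,v)$ be near $0$, and displace $\mathsf a(u,v)$ by a vector $e$ with $|e|\le|v|/2$. Then its preimage under $\mathsf a$ is displaced by $O(|e|/|v|)$. Moreover, $|v|$ is comparable to $|\mathsf a(u,v)|$.

Put $\psi_0=\psi$, and suppose that $|\psi_j(z)-z|\le C_j|z|^l$ on a small ball, with $C_j\le C_0$. At each of the $k$ stages of $\Phi$, the image of $z$ has norm at least a constant times $|\Phi(z)|$. Applying the above remark $k$ times, and then Riemann's extension theorem, we find $\psi_{j+1}$ on the same ball with $\psi_j\circ\Phi=\Phi\circ\psi_{j+1}$ and
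$$|\psi_{j+1}(z)-z|\le CC_j|\Phi(z)|^{l-k}\le C'C_j|z|^{2(l-k)}.$$
The constants $C,C'$ do not depend on $j$. As $2(l-k)>l$, we may take $C_{j+1}=C_j/2$ if the ball was chosen small enough.

The maps $\Psi_j=\psi_j\circ\dots\circ\psi_0$ therefore converge near $0$ to a biholomorphism $\Psi$. They satisfy $\Psi_j\circ\Phi\circ\psi=\Phi\circ\psi_{j+1}\circ\Psi_j$. In the limit, $\Psi\circ\Phi\circ\psi=\Phi\circ\Psi$.
\end{proof}

\vspace{0.2cm}
\noindent{\bf Proof of Theorem~\ref{thm:degeneration}.}
The matrix $D\Phi(0)$ has zero trace and is a product of $k\ge2$ matrices of rank one. So two cyclically consecutive factors have product zero. After a cyclic permutation we may assume that $D\Phi(0)=0$.

\vspace{0.2cm}
\noindent{\bf Step 1.} We choose coordinates $(u,v)$ at each $p_i$. Let $W_i\in\Z_{>0}^2$ be the pair of vanishing orders at $p_k$ of their pull-backs. At $p_0$ take generic linear coordinates, so that $W_0=(n,n)$ with $n\ge2$. For $\tau>0$ and $W=(w_1,w_2)$, write $\tau^W={\rm diag}(\tau^{w_1},\tau^{w_2})$.

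If the entries of $W_i$ differ, then $p_{i+1}$ is the origin of a chart $\pi_i\in\{\mathsf a,\mathsf b\}$, and $\pi_i\circ\tau^{W_{i+1}}=\tau^{W_i}\circ\pi_i$.

If they are equal, call $i$ \emph{balanced}. Then some $u-av$ has higher order than $v$. The coordinates $(u-av,v)$ have orders $W_i'\ge W_i$, and $p_{i+1}$ is the origin of their chart $\mathsf a$. Thus $\pi_i=g_i\circ\mathsf a$ with $g_i$ linear, and $\mathsf a\circ\tau^{W_{i+1}}=\tau^{W_i'}\circ\mathsf a$.

In these coordinates $\Phi=\pi_0\circ\dots\circ\pi_{k-1}\circ\iota$ and $W_k=(1,1)$.

\vspace{0.2cm}
\noindent{\bf Step 2.} We claim that $\Phi_\tau=\tau^{-n}\Phi\,\tau^n$ is a word, of length independent of $\tau$, in the following letters:
\begin{enumerate}
\item[(i)] $k$ charts $\mathsf a$ or $\mathsf b$;
\item[(ii)] dilations $(\tau^eu,v)$ and $(u,\tau^ev)$ with $e>0$, both kinds occurring;
\item[(iii)] biholomorphisms fixing $0$ which converge, on compact subsets of $\C^2$, to invertible diagonal linear maps as $\tau\to0$.
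\end{enumerate}

Choose rational numbers $1=c_0\le c_1\le\dots\le c_k<2$, with $c_{i+1}>c_i$ exactly when $i$ is balanced. Then $\Phi_\tau$ is the composition of the maps $\tau^{-c_iW_i}\pi_i\,\tau^{c_{i+1}W_{i+1}}$, for $0\le i<k$, and of $\tau^{-c_k}\iota\,\tau^n$.

If $i$ is not balanced, the $i$-th factor is $\pi_i$. If $i$ is balanced, it is
$$(\tau^eg_i)\circ\tau^{c_{i+1}(W'_i-W_i)}\circ\mathsf a$$
for some $e>0$. Write $\iota=\iota_1\circ g$, with $g$ linear and $\iota_1$ tangent to the identity. The last factor is then $(\tau^{-c_k}\iota_1\tau^{c_k})\circ(\tau^{n-c_k}g)$. Its first term is of kind (iii), and $n-c_k>0$.

It remains to factor $\tau^eg$ for $g$ linear and $e>0$. Write $g$ as a product of a diagonal matrix and of shears, at least one shear being present, and distribute $\tau^e$ among the shears. The claim follows from
$$\tau^e\begin{pmatrix}1&a\\0&1\end{pmatrix}=\begin{pmatrix}1&0\\0&\tau^e\end{pmatrix}\begin{pmatrix}1&a\tau^e\\0&1\end{pmatrix}\begin{pmatrix}\tau^e&0\\0&1\end{pmatrix}$$
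and the transposed identity.

\vspace{0.2cm}
\noindent{\bf Step 3.} Put $N=3k$. Let $\Phi'_\tau$ be obtained from this word by the substitutions
$$(\tau^eu,v)\rightsquigarrow\big((\tau^e+v^N)u,\,v\big),\qquad(u,\tau^ev)\rightsquigarrow\big(u,\,(\tau^e+u^N)v\big).$$
For fixed $\tau>0$, each substitution inserts a germ of the form $z+O(|z|^{N+1})$. Such a germ can be moved to the right through a local biholomorphism without loss of order, and through $\mathsf a$ or $\mathsf b$ with the loss of at most one order. Hence
$$\Phi'_\tau=\Phi_\tau\circ\psi,\qquad\psi(z)=z+O(|z|^{2k+1}).$$
By Lemma~\ref{l:determinacy}, the germ of $\Phi'_\tau$ at $0$ is conjugate to $\Phi$.

\vspace{0.2cm}
\noindent{\bf Step 4.} The map $((\tau^e+v^N)u,v)$ is the composition of the $N$ maps $((v-b)u,v)$ with $b^N=-\tau^e$. Each of these is a chart of the blow-up at $(0,b)$, and tends to $\mathsf a$ as $\tau\to0$. The same holds for the other substitution, with $\mathsf b$ in place of $\mathsf a$.

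The limit $\Phi'_0$ is therefore a word in $\mathsf a$, $\mathsf b$ and diagonal linear maps, in which both $\mathsf a$ and $\mathsf b$ occur. It is a monomial map whose matrix $A\in{\rm SL}(2,\Z)$ has positive entries. Since $A-1$ is invertible, a diagonal conjugation removes its coefficients. So $\Phi_0'$ defines a hyperbolic Inoue surface $S_0$.

Fix a ball $B$ with $\Phi'_0(\bar B)\subset B$. For small $\tau\ge0$, the word $\Phi'_\tau$ defines a datum on $B$. Its centres and its embedding depend holomorphically on a root of $\tau$, and the number of centres is constant. The associated surfaces $S_\tau$ thus form a deformation of $S_0$. For $\tau>0$ they are blow-ups of $S$, by Step~3 and Lemma~\ref{l:model}. \hfill$\Box$

\vspace{0.2cm}
\noindent{\bf Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor}.}
Hopf surfaces are covered by Proposition~\ref{p:hopf}, and Enoki surfaces by Theorem~\ref{thm:enoki}. The only other Kato surface with $b_2=1$ is a half Inoue surface, and every half Inoue surface has an anti-self-dual Hermitian metric by \cite{FP}. For the remaining Kato surfaces, combine Theorems~\ref{thm:degeneration} and~\ref{thm:enoki}.

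The corollary follows from the theorem, Lemma~\ref{l:degree}, and the classification recalled in the Introduction. \hfill$\Box$

\appendix
\section{A gluing theorem for lcK metrics of small positive scalar curvature}\label{a:gluing}

We adapt the method of Arezzo and Pacard~\cite{AP1,AP2}. The model is the Burns metric
$$\tfrac14dd^c\big(|z|^2+a\log|z|^2\big),\qquad a>0,$$
a scalar-flat K\"ahler metric on the blow-up of $\C^2$ at the origin. We use the following fact from \cite[Sect.~5]{AP1}: for this metric, a solution of $\LL\psi=0$ with $|\psi|\le C(1+|z|)^{1/2}$ is constant.

\begin{thm}\label{A:1}
Let $(J_n,F_n,\theta_n)$ be lcK structures on a compact $4$-manifold $M$, converging smoothly to an lcK structure $(J,F,\theta)$. Suppose that $\sigma(F_n)/\delta_n$ converges smoothly to a function $f>0$, where $\delta_n\downarrow0$. Then, for large $n$, a blow-up of $(M,J_n)$ admits a scalar-flat lcK metric.
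\end{thm}

\begin{proof}
Let $\mathcal P$ be the linearization of $\phi\mapsto\sigma(F+d_\theta d^c_\theta\phi)$. It has principal part $-\Delta^2$, and so has index zero. Put $\mathcal N=\ker\mathcal P^*$ and $d=\dim\mathcal N$. Integrals are taken with the volume form of $F$.

\vspace{0.2cm}
\noindent{\bf Step 1.} We choose the points. The functional $v\mapsto\int vf$ lies in the interior of the convex cone in $\mathcal N^*$ generated by the point evaluations. Otherwise some non-zero $v\in\mathcal N$ would satisfy $v\ge0$ and $\int vf\le0$. Hence there are finitely many points $p_j$, whose evaluations span $\mathcal N^*$, and numbers $m_j^0>0$ such that
\begin{equation}\label{balance}
\int vf=4\pi^2\sum_jm_j^0\,v(p_j),\qquad v\in\mathcal N.
\end{equation}

After convergent conformal changes equal to $1$ at the $p_j$, we may assume that $\theta_n=0$ near these points. This preserves \eqref{balance}. Choose smooth functions $e_1,\dots,e_d$ spanning a complement to the image of $\mathcal P$, and $e'_1,\dots,e'_d$ whose $L^2$ pairing with $\ker\mathcal P$ is non-degenerate. We take all of them supported away from the $p_j$.

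\vspace{0.2cm}
\noindent{\bf Step 2.} We build approximate solutions. At each $p_j$ choose convergent $J_n$-holomorphic coordinates in which $F_n=dd^c(\frac14|z|^2+O(|z|^4))$. Let $\chi_j$ be a fixed cut-off function, equal to $1$ near $p_j$ and supported where $\theta_n=0$. For $m$ near $m^0$ and $n$ large,
$$F_{n,m}=F_n+\frac{\delta_n}4\,dd^c\sum_jm_j\chi_j\log|z|^2$$
extends to an lcK form on the blow-up of $(M,J_n)$ at the $p_j$.

Let $\varrho$ be equal to $(|z|^2+\delta_n)^{1/2}$ near the exceptional curves and comparable to $1$ elsewhere. The metrics $\varrho(x)^{-2}F_{n,m}$ have uniformly bounded geometry on balls of a fixed small radius about $x$. Let $\|\psi\|_{l,\tau}$ be the supremum over $x$ of $\varrho(x)^{-\tau}$ times the $\mathcal C^{l,\alpha}$ norm of $\psi$ on this ball. Then
\begin{equation}\label{error}
\|\sigma(F_{n,m})\|_{0,-2}\le C\delta_n.
\end{equation}

Indeed, where $\varrho^2\le C\delta_n$ the metric differs from a Burns metric by a relative error $O(\varrho^2)$, so its scalar curvature is $O(1)$. Elsewhere near $p_j$, it is the flat metric plus two perturbations, of sizes $O(\varrho^2)$ and $O(\delta_n\varrho^{-2})$. Taken separately, they have scalar curvatures $O(\delta_n)$ and $0$, and their interaction contributes $O(\delta_n\varrho^{-2})$. Away from the $p_j$ the estimate is clear.

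\vspace{0.2cm}
\noindent{\bf Step 3.} We invert the linearization $\mathcal P_{n,m}$ of $\sigma$ at $F_{n,m}$. Write functions as $\phi=\psi+\sum c_j\chi_j$, with $\psi$ vanishing at a chosen point of each exceptional curve. Put $\|\phi\|=\|\psi\|_{4,1/2}+\sum|c_j|$. We claim that for large $n$ and all $b\in\R^d$,
\begin{equation}\label{estimate}
\|\phi\|+|b|\le C\Big(\big\|\mathcal P_{n,m}\phi-\textstyle\sum b_ie_i\big\|_{0,-7/2}+\sum_i\big|\int\phi\,e_i'\big|\Big).
\end{equation}

Otherwise there is a sequence for which the left side is $1$ and the bracket tends to $0$. A subsequence converges away from the $p_j$ to a solution of $\mathcal P\phi=\sum b_ie_i$ with $\phi=c_j+O(|z|^{1/2})$ near $p_j$. The equation then holds across the $p_j$. By the choice of the $e_i$ and $e_i'$, the limits of $b$, $\phi$ and $c_j$ all vanish.

By the Schauder estimates, there are points $x_n$ at which $\varrho^{-1/2}|\psi|$ is bounded below, and necessarily $\varrho(x_n)\to0$. We rescale at $x_n$ and pass to a limit. If $\varrho(x_n)^2/\delta_n\to\infty$, we get a non-zero biharmonic function on $\R^4\setminus\{0\}$ bounded by $C|z|^{1/2}$. This is impossible, as the indicial roots of $\Delta^2$ are integers. In the other case, we get a non-zero solution of $\LL\psi=0$ for a Burns metric, of growth $|z|^{1/2}$, which vanishes at a point. This is impossible too, and \eqref{estimate} follows.

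As the index is zero, the operator $(\phi,b)\mapsto(\mathcal P_{n,m}\phi-\sum b_ie_i,\,(\int\phi\,e'_i)_i)$ is invertible, with uniformly bounded inverse.

\vspace{0.2cm}
\noindent{\bf Step 4.} We solve the equation modulo the $e_i$. We have $|d_{\theta_n}d^c_{\theta_n}\phi|\le C\delta_n^{-3/4}\|\phi\|$. So, for $\|\phi\|,\|\phi'\|\le C\delta_n$, the non-linear part $\mathcal Q$ of $\sigma$ satisfies
$$\|\mathcal Q(\phi)-\mathcal Q(\phi')\|_{0,-7/2}\le C'\delta_n^{1/4}\|\phi-\phi'\|.$$
By \eqref{error}, \eqref{estimate} and the contraction principle, there are $\phi_n(m)$ and $b^n(m)$, uniformly bounded and continuous in $m$, with
$$\sigma\big(F_{n,m}+\delta_n\,d_{\theta_n}d^c_{\theta_n}\phi_n(m)\big)=\delta_n\sum_ib_i^n(m)\,e_i.$$

\vspace{0.2cm}
\noindent{\bf Step 5.} We choose $m$. Let $m_n\to m$, and let $(\phi,b)$ be a subsequential limit of $(\phi_n(m_n),b^n(m_n))$. Away from the $p_j$, the function $U=\phi+\frac14\sum m_j\chi_j\log|z|^2$ satisfies $f+\mathcal PU=\sum b_ie_i$. On $\R^4$, $-\Delta^2(\frac14\log|z|^2)$ is $4\pi^2$ times the Dirac mass at the origin. Pairing the distribution $\mathcal PU$ with $v\in\mathcal N$ therefore gives
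$$\sum_ib_i\int ve_i=\int vf-4\pi^2\sum_jm_jv(p_j).$$

So $b^n$ converges uniformly to an affine map of $m$. By Step~1, this map is surjective and vanishes at $m^0$. Restrict it to a $d$-dimensional affine subspace through $m^0$ on which it is bijective. Brouwer's theorem then gives, for large $n$, a value of $m$ with $b^n(m)=0$. The corresponding lcK metric is scalar-flat, and it is smooth by elliptic regularity.
\end{proof}

\end{document}
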